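\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathcal E}}
\def\n{{\mathbf n}}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Uniform Fourier restriction for convex surfaces]{Uniform Fourier restriction for convex surfaces beyond the Stein--Tomas exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier transform restricts from $L^p(\R^3)$ to $L^{p'/2}$ of the affine surface measure of an arbitrary convex surface for $1\le p<7/5$, with a constant depending only on $p$. The estimate is affine invariant and passes the Stein--Tomas exponent $4/3$. It requires no regularity, symmetry or multiplicity hypothesis. The main tool is a multilinear restriction estimate without loss for Lipschitz surfaces whose normals point in many directions. As corollaries, we obtain a uniform maximal restriction theorem and a pointwise description of the restriction operator.
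\end{abstract}
\maketitle

\section{Introduction}

A Fourier restriction estimate for a hypersurface $S\subseteq\R^n$ carrying a measure $\mu$ is an inequality
\begin{equation}\label{eq:restriction}
\|\widehat f\|_{L^q(S,\mu)}\le C\|f\|_{L^p(\R^n)},\qquad f\in\mathcal S(\R^n).
\end{equation}
If $\mu$ is surface area, the exponents and the constant deteriorate where $S$ flattens. The affine surface measure is expected to compensate exactly for this. In its uniform version, the \emph{affine restriction conjecture} predicts that, for this measure, \eqref{eq:restriction} holds on all convex hypersurfaces with a single constant whenever
\[
1\le p<\frac{2n}{n+1},\qquad\qquad q=\frac{n-1}{n+1}\,p'.
\]
The sphere shows that the first condition is necessary. The second, the \emph{scaling line}, is forced by dilations.

In the plane the conjecture is a theorem. Sj\"olin \cite{Sj} proved it for $C^2$ convex curves. Fraccaroli \cite{F} removed the regularity assumption, and he also extended the maximal restriction theorem of M\"uller, Ricci, and Wright \cite{MRW} to all convex curves.

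The question in higher dimensions was raised by Carbery and Ziesler \cite{CZ}, who related it to the affine isoperimetric inequality; see also Hickman \cite{Hi}. Most of the work in $\R^3$ concerns the Stein--Tomas range $p\le4/3$. Classes of surfaces of revolution were treated in \cite{AS,CKZ,O1}, and graphs of homogeneous polynomials in \cite{CKZ2}. Oberlin \cite{O1,O2} obtained uniform estimates assuming that certain maps built from the surface have bounded multiplicity. Li \cite{Li} treated compact smooth surfaces up to an arbitrarily small loss, with constants depending on the surface.

Beyond the Stein--Tomas exponent, Stovall \cite{Sto} obtained estimates on the scaling line for polynomial surfaces of revolution with non-negative coefficients. A proof of the restriction conjecture for compact smooth positively curved surfaces in $\R^3$ has recently been released \cite{OA}, again with constants depending on the surface. We do not use it.

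In this paper we treat arbitrary \emph{convex surfaces}, that is, boundaries of non-empty open convex sets in $\R^3$. By Alexandrov's theorem, such a surface has a Gaussian curvature $K$ at almost every point.

\begin{definition}[Affine surface measure]
The \emph{affine surface measure} of a convex surface is $d\mu=K^{1/4}\,d\mathcal H^2$. On the graph of a convex function $\phi$ it is $(\det D^2\phi(\xi))^{1/4}d\xi$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $1\le p<7/5$ and $q=p'/2$. There exists $C=C(p)<\infty$ such that for every convex surface $S\subseteq\R^3$ and every $f\in\mathcal S(\R^3)$ we have
\[
\|\widehat f\|_{L^q(S,\mu)}\le C\|f\|_{L^p(\R^3)}.
\]
\end{theorem}

The Stein--Tomas range is $p'\ge4$, the theorem gives $p'>7/2$, and the conjecture is $p'>3$. Thus we do not prove the full conjecture, and we prove nothing for $n\ge4$. To our knowledge, no estimate on the scaling line with $p>4/3$ was known for general convex surfaces.

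The difficulty is that $\mu$ may be carried by many tiny caps, separated by flat pieces whose sizes range over arbitrarily many scales. There is then no uniform Fourier decay, and a loss $R^\varepsilon$ in a ratio $R$ of scales cannot be afforded. We therefore need a multilinear estimate that does not see the number of scales.

\begin{definition}
Let $v\in\R^2$ and $\kappa>0$. A \emph{$(v,\kappa)$-beam} is a function on $\R^2\times\R$ of the form
\[
\rho(y,t)=\|e^{2\pi it\phi(D)}f(y)\|_H^2,
\]
where $\phi\colon\R^2\to\R$ is Lipschitz with $|\nabla\phi-v|\le\kappa$, $H$ is a separable Hilbert space, and $f\in L^2(\R^2;H)$. Its \emph{flux} is $\Phi(\rho)=\|f\|_2^2=\int\rho(y,t)\,dy$.
\end{definition}

\begin{theorem}\label{thm:broad}
Let $0<\sigma<1$ and $C_0\ge1$. There exist $\kappa>0$ and $A<\infty$ with the following property. Let $\beta=(\beta_v)$ be a probability measure with finite support $V\subseteq\{|v|\le2\}$ such that
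\begin{equation}\label{eq:frostman}
\beta(\Sigma)\le C_0\tau^\sigma\qquad\text{for every strip $\Sigma\subseteq\R^2$ of width $\tau\ge\kappa$.}
\end{equation}
For every $v\in V$ let $\rho_v$ be a continuous $(v,\kappa)$-beam. Then
\[
\Big|\Big\{x\in\R^3\colon\min_{v\in V}\rho_v(x)\ge1\Big\}\Big|\le A\prod_{v\in V}\Phi(\rho_v)^{3\beta_v/2}.
\]
\end{theorem}

This has the homogeneity of the endpoint trilinear estimate conjectured by Bennett, Carbery, and Tao \cite{BCT}, with many directions in place of three. Its proof uses the discretized projection theorem of Bourgain \cite{B} and He \cite{He}. It also uses a quantitative form of the principle that a measure spread along enough directions is absolutely continuous, which comes from Alberti, Cs\"ornyei, and Preiss \cite{ACP} and De Philippis and Rindler \cite{DR}. We deduce Theorem~\ref{thm:main} by an affine invariant version of the broad--narrow argument of Bourgain and Guth \cite{BG}.

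Through a theorem of Kova\v c \cite{K}, we have two corollaries in the spirit of \cite{F,MRW}.

\begin{corollary}\label{cor:max}
Let $1<p<7/5$ and $q=p'/2$. There exists $C=C(p)<\infty$ such that for every convex surface $S$ and every $f\in L^p(\R^3)$ we have
\[
\Big\|\sup_{r>0}\Big|\fint_{B(\cdot,r)}\widehat f\,\Big|\Big\|_{L^q(S,\mu)}\le C\|f\|_{L^p(\R^3)}.
\]
\end{corollary}

\begin{corollary}\label{cor:ae}
Let $1<p<7/5$, let $S$ be a convex surface, and let $\mathcal R$ be the restriction operator given by Theorem~\ref{thm:main}. If $f\in L^p(\R^3)$, then $\fint_{B(z,r)}\widehat f\to\mathcal Rf(z)$ as $r\to0$ for $\mu$-almost every $z\in S$.
\end{corollary}

\subsection*{Guide to the paper}
Section~\ref{sec:prelim} collects notation and geometric facts. Section~\ref{sec:broad} contains the proof of Theorem~\ref{thm:broad}, and Section~\ref{sec:main} those of Theorem~\ref{thm:main} and the corollaries.

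\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $a\lesssim b$ if $a\le Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. The constants $C$ and $c$ may change from one occurrence to the next. We denote by $N_\delta(Y)$ the $\delta$-covering number of $Y$. Ellipsoids in $\R^3$ are centred at the origin, while ellipses in $\R^2$ have arbitrary centres and are dilated about them.

For $|v|\le2$ we set $e_v=(-v,1)$ and $\Pi_v(y,t)=y+tv$, the projection along $e_v$. If $e\in\R^3$ is a unit vector, each of the conditions $|\Pi_ve|\le\gamma$ and $|e\cdot e_v|\le\gamma$ confines $v$ to a strip of width $O(\gamma)$. Under \eqref{eq:frostman} we therefore have
\begin{equation}\label{eq:angles}
\beta\{v\colon|\Pi_ve|\le\gamma\}+\beta\{v\colon|e\cdot e_v|\le\gamma\}\lesssim C_0\gamma^\sigma,\qquad\gamma\ge\kappa.
\end{equation}

\subsection{Real analysis}

\begin{theorem}[He \cite{He}, Theorem~1]\label{thm:he}
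Let $\sigma_1>0$ and let $I\subseteq(0,3)$ be a compact interval. There exists $\varepsilon>0$ such that the following holds for all small $\delta$ and all $\alpha\in I$. Let $Y\subseteq B(0,1)\subseteq\R^3$ satisfy
\[
N_\delta(Y)\ge\delta^{-\alpha+\varepsilon},\qquad N_\delta(Y\cap B(x,\tau))\le\delta^{-\varepsilon}\tau^{\sigma_1}N_\delta(Y)\quad(x\in\R^3,\ \tau\ge\delta).
\]
Let $\beta$ be a probability measure on $\{|v|\le2\}$ giving mass at most $\delta^{-\varepsilon}\tau^{\sigma_1}$ to every strip of width $\tau\ge\delta$. Then, for all $v$ outside a set of $\beta$-measure at most $\delta^\varepsilon$, every $Y'\subseteq Y$ with $N_\delta(Y')\ge\delta^\varepsilon N_\delta(Y)$ satisfies
\[
N_\delta(\Pi_vY')\ge\delta^{-2\alpha/3-\varepsilon}.
\]
\end{theorem}

The statement in \cite{He} is for one value of $\alpha$ and for orthogonal projections, here onto $e_v^\perp$. The form above follows by decreasing $\varepsilon$ and using the compactness of $I$.

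\begin{lemma}\label{lem:net}
There is a family $\mathcal N$ of ellipses with the following properties.
\begin{enumerate}
\item Every ellipse lies in a member of $\mathcal N$ of comparable area.
\item Fix a Euclidean norm on $\R^2$ whose unit disc has area $\approx1$, a point $u$, and $W,D>0$. There are $O(D^2/W)$ members $E$ with $u\in3E$, $|E|\approx W$, and $\diam E\approx D$. If $|u'-u|\gtrsim D$, only $O(1)$ of them satisfy $u'\in3E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ellipses form the homogeneous space $\mathrm{Aff}(2)/O(2)$. Let $\mathcal N$ be a maximal $1$-separated set for an invariant Riemannian metric. Approximating a fixed dilate of a given ellipse yields (1). Among the ellipses in (2), those whose major axis is within $O(W/D^2)$ of a given direction form a set of bounded diameter, because one affine map makes all of them comparable to the unit disc. The condition $u'\in3E$ determines the direction to this precision.
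\end{proof}

\subsection{Convex surfaces}
We call $S$ \emph{regular} if it is the image under an invertible linear map of the graph of a smooth function on $\R^2$ with positive definite Hessian. Its \emph{affine conormal} $\n$ is $K^{-1/4}$ times the outer unit normal. The part of $S$ where $\n_3<0$ is the graph of a smooth function $\phi$ with positive definite Hessian on an open convex set, and there
\[
\n=(\det D^2\phi)^{-1/4}(\nabla\phi,-1).
\]
A linear map $T$ with $|\det T|=1$ preserves $\mu$ and replaces $\n$ by $(T^{t})^{-1}\n$. Dilating $S$ by $a$ multiplies $\mu$ by $a^{3/2}$.

The second part of the next lemma is a simple instance of Gressman's determinant estimates \cite{G}.

\begin{lemma}\label{lem:conormal}
Let $S$ be regular.
\begin{enumerate}
\item For every symmetric convex set $L\subseteq\R^3$ we have $\mu\{\n\in L\}\le3|L|$.
\item If $0<\mu(A)<\infty$, the triples in $A^3$ whose conormals have determinant at least $\mu(A)/200$ in absolute value have measure at least $\mu(A)^3/8$.
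\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $S$ is a graph. The map $(r,\xi)\mapsto r(\nabla\phi(\xi),-1)$ is injective for $r>0$ and has Jacobian $r^2\det D^2\phi$. Integrating over $\n(\xi)\in L$ and $0<r<(\det D^2\phi)^{-1/4}$ gives (1).

For (2), draw four independent points from $A$. With probability at least $1/4$, the absolute determinant $\Delta$ of the first three conormals is the largest among the four triples. By Cramer's rule, the fourth conormal then lies in a symmetric parallelepiped of volume $8\Delta$ determined by the first three. By (1), we get $1/4\le\mathbb E\min(1,24\Delta/\mu(A))$, which implies the claim.
\end{proof}

For a point $\xi$ in the domain of $\phi$ we define the quadratic form
\[
Q_\xi(u)=\det D^2\phi(\xi)\,\langle D^2\phi(\xi)^{-1}u,u\rangle,\qquad u\in\R^2.
\]

\begin{lemma}\label{lem:bilinear}
Let $E$ be an ellipse. Let $f_1,f_2$ be bounded functions with disjoint compact supports on which $\nabla\phi\in E$, and let $F_i(y,t)=\int e^{2\pi i(y\cdot\xi+t\phi(\xi))}f_i(\xi)\,d\xi$. Then
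\[
\int_{\R^3}|F_1F_2|^2\le8|E|\iint\frac{|f_1(\xi)f_2(\xi')|^2}{Q_\xi(\nabla\phi(\xi)-\nabla\phi(\xi'))}\,d\xi\,d\xi'.
\]
\end{lemma}

\begin{proof}
Fix $(\zeta,\tau)\in\R^2\times\R$ and let $\Psi(\xi)=\phi(\xi)+\phi(\zeta-\xi)$. Then
\[
\widehat{F_1F_2}(\zeta,\tau)=\int_{\{\Psi=\tau\}}f_1(\xi)f_2(\zeta-\xi)\frac{d\mathcal H^1}{|\nabla\Psi|}.
\]
The level curve is convex, so the polar angle $\theta$ of $\nabla\Psi$ is monotone along it and varies by at most $2\pi$. Since $D^2\Psi\ge D^2\phi(\xi)$, the curvature of the curve is at least $Q_\xi(\nabla\Psi)/|\nabla\Psi|^3$. On the support of the integrand we have $\nabla\Psi\in E-E$. Integrating over that support,
\[
\int Q_\xi(\nabla\Psi)\frac{d\mathcal H^1}{|\nabla\Psi|}\le\int|\nabla\Psi|^2\,d\theta\le2|E-E|=8|E|.
\]
We conclude by Cauchy--Schwarz, Plancherel, and the coarea formula.
\end{proof}

\section{Proof of Theorem~\ref{thm:broad}}\label{sec:broad}

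In this section implicit constants depend only on $\sigma$ and $C_0$. We fix a Schwartz function $\chi$ on $\R^3$ with $|\chi|\ge1$ on $B(0,10)$ and $\widehat\chi$ supported in $B(0,1)$. The \emph{local flux} of a beam through $B=B(x_0,r)$ is
\[
\Phi_B(\rho)=\frac1r\int\rho(x)\Big(1+\frac{|x-x_0|}r\Big)^{-200}dx.
\]
The integral of $\rho$ over a ball of radius $R$ is at most $2R\,\Phi(\rho)$. Hence $\Phi_B(\rho)\lesssim\Phi(\rho)$, and for $R\ge r$ the region $|x-x_0|\ge R$ contributes $O((r/R)^{199}\Phi(\rho))$ to $\Phi_B(\rho)$.

We need two auxiliary lemmata. The first concerns a single beam.

\begin{lemma}\label{lem:beam}
Let $\rho$ be a $(v,\kappa)$-beam of flux $1$, with $|v|\le2$, and let $\kappa,\gamma\in(0,1]$.
\begin{enumerate}
\item For every ball $B$ there is a $(v,\kappa)$-beam $\rho'$ with $\rho'\ge\rho$ almost everywhere on $10B$ and $\Phi(\rho')\lesssim\Phi_B(\rho)$.
\item If $\gamma\ge4\kappa$, then for every $x_0$ we have
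\[
\int_{\{|\Pi_v(x-x_0)|\ge\gamma|x-x_0|\}}\frac{\rho(x)}{|x-x_0|}\,dx\lesssim\frac1\gamma.
\]
\item Let $B_i=B(x_i,r_i)$, $1\le i\le M$, and $d_{ij}=|\Pi_v(x_i-x_j)|$. Assume $M\kappa\le\gamma$ and $d_{ij}\ge\gamma|x_i-x_j|$. Assume also that either $d_{ij}\ge M(r_i+r_j)$ for all $i\ne j$, or $d_{ij}\ge r_i=r_j$ for all $i\ne j$. Then $\sum_i\Phi_{B_i}(\rho)\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U_t=e^{2\pi it\phi(D)}$ and $F(y,t)=U_tf(y)$.

(1) Let $B=B(x_0,r)$ and $G=\chi((\cdot-x_0)/r)F$. Its Fourier transform is supported where $|\tau-\phi(\xi)|\le4/r$. Thus
\[
G(\cdot,t)=\int_{|a|\le4/r}e^{2\pi iat}U_tg_a\,da,\qquad\widehat{g_a}(\xi)=\widehat G(\xi,\phi(\xi)+a).
\]
By Cauchy--Schwarz, $\|G\|_H^2\le\rho'\coloneqq\frac8r\int\|U_tg_a\|_H^2\,da$. This is a beam of flux $\frac8r\|G\|_2^2\lesssim\Phi_B(\rho)$.

For (2) and (3) we use the coordinates $(\Pi_vx,t)$, in which $|\nabla\phi|\le\kappa$.

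(2) Let $x_0=0$. For $\omega\in\R^2$ with $|\omega|\le2/\gamma$, the map $\xi\mapsto\xi+\omega\phi(\xi)$ is $2$-bi-Lipschitz. Plancherel's theorem then gives $\int\rho(y,y\cdot\omega)\,dy\lesssim1$. We average in $\omega$ and note that the distribution of $y\cdot\omega$ has density $\gtrsim\gamma/|y|$ on $|t|\le|y|/\gamma$.

(3) For each $k\ge0$ the indices split into $O(4^k)$ classes, in each of which $d_{ij}\ge10\cdot2^k(r_i+r_j)$. Under the first assumption we take one class if $M\ge10\cdot2^k$, and singletons otherwise. It suffices to show that in each class
\begin{equation}\label{eq:class}
\sum_i(2^kr_i)^{-1}\int_{2^kB_i}\rho\lesssim1.
\end{equation}
Let $D_i=\Pi_v(2^kB_i)$. For a suitable time $t_i$ in the range of $2^kB_i$, the $i$th term is at most $2\|P_if\|_2^2$, where $P_i=U_{-t_i}1_{D_i}U_{t_i}$ is an orthogonal projection.

For $i\ne j$ the convex sets $D_i,D_j$ are at distance at least $d_{ij}/2$, and $|t_i-t_j|\lesssim d_{ij}/\gamma$. Choose a function $\psi$ of one linear coordinate, equal to $1$ on $D_i$ and to $0$ on $D_j$, with $\int_\R|\zeta||\widehat\psi(\zeta)|\,d\zeta\lesssim1/d_{ij}$. The commutator of $U_t$ with a modulation of frequency $\zeta$ has norm at most $2\pi\kappa|t||\zeta|$. Therefore
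\[
\|P_iP_j\|\le\|[\psi,U_{t_i-t_j}]\|\lesssim\kappa/\gamma\le1/M.
\]
Since $\|\sum_iP_i\|\le\max_i\sum_j\|P_iP_j\|$, we obtain \eqref{eq:class}.
\end{proof}

The second lemma says that fine fluctuations cancel when we average over directions. We denote by $e^{s\Delta}$ the heat semigroup on $\R^3$.

\begin{lemma}\label{lem:mixing}
Let $\kappa\le\delta\le1$, let $\beta$ satisfy \eqref{eq:frostman}, and let $\rho_v$ be $(v,\kappa)$-beams of flux $1$. Define
\[
u_v(s)=e^{s\Delta}(|\chi|^2\rho_v),\qquad\ell_v=\log(1+u_v),\qquad\ell=\sum_v\beta_v\ell_v.
\]
Then $\partial_s\ell\ge\Delta\ell$ and $\int_0^\delta\int_{\R^3}|\nabla\ell|^2\,dx\,ds\lesssim\delta^{\sigma/12}$.
\end{lemma}

\begin{proof}
We have $\partial_s\ell_v=\Delta\ell_v+|\nabla\ell_v|^2$. Moreover $\|\ell_v(s)\|_1+\|\ell_v(s)\|_2^2\lesssim\|u_v(s)\|_1\lesssim1$. Hence
\begin{equation}\label{eq:energy}
\int_0^\delta\int|\nabla\ell_v|^2\lesssim1.
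\end{equation}
Let $A_v=\int_0^\delta e^{s\Delta}|\nabla\ell_v|^2\,ds$. We integrate the identity
\[
e^{s\Delta}|\nabla\ell_v|^2=\partial_s(e^{s\Delta}\ell_v)-2e^{s\Delta}\Delta\ell_v,
\]
and we estimate the last term by duality, using \eqref{eq:energy} and $\int_0^\infty\|\nabla e^{s\Delta}h\|_2^2\,ds=\|h\|_2^2/2$. This gives $\|A_v\|_2\lesssim1$.

Next, let $a_v=(\int_0^\delta e^{s\Delta}|e_v\cdot\nabla u_v|^2\,ds)^{1/2}$. We claim that
\begin{equation}\label{eq:weak}
\|a_v\|_{L^{1,\infty}}\lesssim\delta^{1/2}.
\end{equation}
For a frequency $k=(k',k_3)$ put $\zeta=\delta^{-1/2}k\cdot e_v$ and $J=(|k'|^2+\delta^{-1})^{1/2}$. The spectrum of $|\chi|^2\rho_v$ lies where $|k\cdot e_v|\le\kappa|k'|+C$, hence where $|\zeta|\le CJ$. Let $\psi\in C_c^\infty(\R)$ equal $1$ on $[-C,C]$. Then $a_v$ is the pointwise norm of the image of $|\chi|^2\rho_v$ under the multiplier
\[
2\pi i\,\delta^{1/2}\zeta\,\psi(\zeta/J)\cdot e^{-4\pi^2s|k|^2}e^{2\pi i\sqrt{2s}\,\omega\cdot k}.
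\]
It takes values in the $L^2$ space of the variables $s\in(0,\delta)$ and $\omega\in\R^3$, the latter with Gaussian measure. Consider derivatives of order $j$ in $(k',\zeta)$. Those of the factor before the dot are $O(\delta^{1/2}J^{1-j})$, and those of the factor after it have norm $O(J^{-1-j})$. Since $J\gtrsim|(k',\zeta)|$ on the support, Mikhlin's condition holds in these coordinates with constant $O(\delta^{1/2})$. The weak type $(1,1)$ bound for Hilbert space valued multipliers \cite[Chapters II and IV]{St} is invariant under linear changes of variables, and \eqref{eq:weak} follows.

Since $|e_v\cdot\nabla\ell_v|\le\min(|e_v\cdot\nabla u_v|,3|\nabla\ell_v|)$, we obtain
\begin{equation}\label{eq:along}
\int_0^\delta\int|e_v\cdot\nabla\ell_v|^2\le\int_{\{a_v\le1\}}a_v^2+9\int_{\{a_v>1\}}A_v\lesssim\delta^{1/4}.
\end{equation}
Finally, at each frequency $k$ we split the sum defining $\widehat\ell(k)$ according to whether $|k\cdot e_v|\le\gamma|k|$. By Cauchy--Schwarz and \eqref{eq:angles},
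\[
|k|^2|\widehat\ell|^2\lesssim\gamma^\sigma\sum_v\beta_v|k|^2|\widehat{\ell_v}|^2+\gamma^{-2}\sum_v\beta_v|k\cdot e_v|^2|\widehat{\ell_v}|^2.
\]
We integrate, use \eqref{eq:energy} and \eqref{eq:along}, and take $\gamma=\delta^{1/12}$.
\end{proof}

To prove the theorem, we pass to a cube on which the inequality is nearly extremal. We then show that there the set must fill a definite portion of a ball.

\begin{proof}[Proof of Theorem~\ref{thm:broad}]
Put $b=2+3/\sigma$, $\sigma_1=1/(11b)$, and $\sigma_2=\sigma/24$. Let $\varepsilon$ be given by Theorem~\ref{thm:he} for $\sigma_1$ and $I=[\sigma_1/2,3-\sigma_2/10]$, and let $\varepsilon'=\min(\varepsilon,\sigma_1,\sigma_2)/100$. Let $\delta$ be a power of $2$, sufficiently small in terms of $\sigma$ and $C_0$, and set $\kappa=\delta^b$. Implicit constants do not depend on $\delta$.

\textbf{Part~I: an extremal cube.}
Let $X$ be a compact subset of $\{\min_v\rho_v\ge1\}$ of positive measure. For an axis-parallel cube $Q$, let $\varphi_v(Q)$ be the infimum of the fluxes of the $(v,\kappa)$-beams dominating $\rho_v$ almost everywhere on $Q$. Define
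\[
A_*=\sup_{Q\colon Q\cap X\ne\varnothing}|X\cap Q|\prod_v\varphi_v(Q)^{-3\beta_v/2}.
\]
It suffices to bound $A_*$. By continuity, there is $r_0>0$ such that $\varphi_v(Q)\ge\min(r,r_0)^2/2$ for every cube of side $r$ meeting $X$. Hence $A_*<\infty$.

Fix a cube $Q$ attaining half of the supremum. Choose beams $\rho_v'\ge\rho_v$ on $Q$ with $\Phi(\rho'_v)\le2\varphi_v(Q)$, and put $\widetilde\rho_v=\rho_v'/\Phi(\rho'_v)$. Let $m$ be normalized Lebesgue measure on $X\cap Q$.

If a ball $B$ meets $X\cap Q$, there is a cube $Q'$ with $B\cap Q\subseteq Q'\subseteq10B\cap Q$. Lemma~\ref{lem:beam}(1) gives $\varphi_v(Q')\lesssim\Phi_B(\widetilde\rho_v)\varphi_v(Q)$. Comparing $Q'$ with $Q$ in the definition of $A_*$, we obtain
\begin{equation}\label{eq:H}
m(B)^{2/3}\lesssim\prod_v\Phi_B(\widetilde\rho_v)^{\beta_v}\qquad\text{for every ball $B$.}
\end{equation}

We record a consequence. Suppose that $m(B_i)\ge\theta$ for $1\le i\le M$, and that $\sum_i\Phi_{B_i}(\widetilde\rho_v)\le a$ for all $v$ outside a set of measure at most $1/100$. We average the logarithm of \eqref{eq:H} over $i$, and use Jensen's inequality and $\Phi_B(\widetilde\rho_v)\lesssim1$. This gives
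\begin{equation}\label{eq:H2}
\theta^{2/3}\lesssim(a/M)^{0.99}.
\end{equation}

\textbf{Part~II: few annuli matter.}
Fix $x_0$, and let $M$ be the number of annuli $\{2^k\le|x-x_0|<2^{k+1}\}$ of mass at least $\theta$. We claim that $M\lesssim\theta^{-3/4}$. Since $M\le1/\theta$, we may assume that $\theta$ is small.

In each such annulus choose the centre $x_i$ of a ball $B_i$ of radius $\theta^{0.01}2^k$ and mass $\gtrsim\theta^{1.03}$. Let $\gamma\approx1$ be small. We keep $\gtrsim M$ of these balls, for which the directions of $x_i-x_0$ are within $\gamma$ of a fixed unit vector $e$.

By \eqref{eq:angles}, we have $|\Pi_ve|\ge20\gamma$ outside a set of measure $1/100$. For such $v$, the balls $B(x_i,\gamma|x_i-x_0|)$ have bounded overlap and lie in the region of Lemma~\ref{lem:beam}(2). Including the tails, we get
\[
\sum_i\Phi_{B_i}(\widetilde\rho_v)\lesssim\theta^{-0.01}+M\theta^{1.99}\lesssim\theta^{-0.01}.
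\]
Now \eqref{eq:H2} gives $\theta^{0.69}\lesssim(\theta^{-0.01}/M)^{0.99}$, which proves the claim.

It follows that a set meeting every annulus in mass at most $\theta$ has mass $O(\theta^{1/4})$. Equivalently,
\begin{equation}\label{eq:annulus}
\text{a set of mass $\eta$ has mass $\gtrsim\eta^4$ in some dyadic annulus centred at $x_0$.}
\end{equation}

\textbf{Part~III: non-concentration.}
Let $r(x,\eta)$ be the least radius with $m(B(x,r))=\eta$. For $\delta\le\eta\le\delta^{\varepsilon'}$ we claim that
\begin{equation}\label{eq:isolated}
m\{x\colon r(x,\eta^{1.1})\le\eta^br(x,\eta)\}\le\eta^{0.1}.
\end{equation}
Otherwise, Vitali's lemma gives $M=\lceil\eta^{-0.9}\rceil$ points $x_i$ in this set such that the balls $B(x_i,r(x_i,\eta)/5)$ are disjoint. Let $r_i=r(x_i,\eta^{1.1})$ and $\gamma=\eta^{3/\sigma}$. By \eqref{eq:angles}, outside a set of $v$ of measure $O(M^2\eta^3)\le1/100$ we have
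\[
|\Pi_v(x_i-x_j)|\ge\gamma|x_i-x_j|\ge\tfrac15\eta^{-2}(r_i+r_j)\ge M(r_i+r_j),\qquad i\ne j.
\]
Moreover $M\kappa\le\gamma$. Lemma~\ref{lem:beam}(3) and \eqref{eq:H2} give $\eta^{0.74}\lesssim\eta^{0.89}$, which is false for small $\delta$.

Let $\eta_0=\delta^{\varepsilon'}$ and $\eta_{j+1}=\eta_j^{1.1}$, and let $J$ be the first index with $\eta_J\le\delta$. By \eqref{eq:isolated}, there is a set $G\subseteq X\cap Q$ with $m(G)\ge1/2$ on which
\[
r(x,\eta_j)\ge(\eta_0\cdots\eta_{j-1})^b\,r(x,\eta_0)\ge\eta_j^{10b}\,r(x,\eta_0),\qquad j\le J.
\]
Placing $\tau$ between two consecutive numbers $\eta_j^{10b}$, or above all of them, we deduce
\begin{equation}\label{eq:decay}
m\big(B(x,\tau\,r(x,\eta_0))\big)\le\eta_0^{-1}\tau^{\sigma_1},\qquad x\in G,\ \tau\ge\delta.
\end{equation}

We now fix a common scale. Select disjoint balls $B(x_i,r(x_i,\eta_0))$ with $x_i\in G$, each time with radius at most twice the smallest available. The process stops after at most $1/\eta_0$ steps. Every $x\in G$ then satisfies $|x-x_i|\le3r(x,\eta_0)$ for some $i$, so one index $i$ serves a subset of mass at least $\eta_0/2$. By \eqref{eq:annulus}, this subset has a part $G'$ of mass $\gtrsim\eta_0^4$ in one annulus centred at $x_i$.

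Translations and dilations preserve beams and, after renormalizing the flux, \eqref{eq:H}. We may thus assume that the annulus is $\{1/4\le|x|<1/2\}$. Then $r(x,\eta_0)\ge1/12$ on $G'$, and \eqref{eq:decay} yields
\begin{equation}\label{eq:nonconc}
m(G')\gtrsim\delta^{4\varepsilon'},\qquad m(G'\cap B(x,\tau))\lesssim\delta^{-\varepsilon'}\tau^{\sigma_1}\quad(x\in\R^3,\ \tau\ge\delta).
\end{equation}

\textbf{Part~IV: the set fills a portion of the unit ball.}
By pigeonholing, there are $\alpha$ and a family $\mathcal Q$ of dyadic cubes of side $\delta$ such that
\[
\delta^\alpha\le m(G'\cap q)\le2\delta^\alpha\quad(q\in\mathcal Q),\qquad\#\mathcal Q\ge\delta^{-\alpha+5\varepsilon'}.
\]
By \eqref{eq:nonconc} we have $\alpha\ge\sigma_1/2$. We distinguish two cases.

\textbf{Case~I: $\alpha\le3-\sigma_2/10$.}
We show that this case does not occur. By \eqref{eq:nonconc} and \eqref{eq:frostman}, Theorem~\ref{thm:he} applies to the set $Y$ of centres of the cubes in $\mathcal Q$. Let
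\[
Y_v=\{x\in Y\colon\Phi_{B(x,\delta)}(\widetilde\rho_v)>\delta^{2\alpha/3+\varepsilon/2}\}.
\]
A subset of $Y_v$ with $\delta$-separated projections has $O(\delta^{-2})$ elements, so Lemma~\ref{lem:beam}(3) applies to it with $\gamma=\delta/2$. Thus $N_\delta(\Pi_vY_v)\lesssim\delta^{-2\alpha/3-\varepsilon/2}$.

By Theorem~\ref{thm:he}, we have $\#Y_v\lesssim\delta^\varepsilon\#Y$ outside a set of $v$ of measure $\delta^\varepsilon$. Hence some $x\in Y$ satisfies $\beta\{v\colon x\in Y_v\}\lesssim\delta^\varepsilon$. Then \eqref{eq:H} for $B(x,\delta)$ gives $\delta^{2\alpha/3}\lesssim\delta^{2\alpha/3+\varepsilon/2}$, a contradiction.

\textbf{Case~II: $\alpha>3-\sigma_2/10$.}
Let $\Theta=\delta^{-\sigma_2}$. We show that $|X\cap Q|\ge1/(2\Theta)$. Suppose not, so that $m$ has density larger than $2\Theta$ on $X\cap Q$.

Let $m'$ be the restriction of $m$ to $G'\cap\bigcup\mathcal Q$. Its mass is at least $\delta^{5\varepsilon'}$, and its average density on each dyadic cube of side $\delta$ is at most $2\Theta^{0.1}$. The maximal dyadic cubes $q'$ with $m'(q')\ge\Theta|q'|$ therefore have side less than $\delta$. They satisfy $m'(q')\le8\Theta|q'|$ and carry all of $m'$. Let $Z$ be a finite union of them carrying half of $m'$. Then
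\begin{equation}\label{eq:Z}
|Z|\ge\Theta^{-1.1},\qquad e^{\delta\Delta}1_Z\lesssim\Theta^{-0.9}\le\Theta^{0.2}|Z|.
\end{equation}

Let $u_v,\ell_v,\ell$ be defined from $\widetilde\rho_v$ as in Lemma~\ref{lem:mixing}, and let $R=\Theta^{0.1}$. For $x\in Z$ in a cube $q'$ of side $r$, put $s(x)=R^2r^2<\delta$. We estimate from both sides
\[
\mathcal I=\fint_Z\big(e^{s(x)\Delta}\ell(s(x))\big)(x)\,dx.
\]

For $B=B(x,2r)$, \eqref{eq:H} gives $\prod_v(r^{-2}\Phi_B(\widetilde\rho_v))^{\beta_v}\gtrsim\Theta^{2/3}$. Splitting the integral defining $\Phi_B$ at distances $Rr$ and $1$ from $x$, we also have
\[
r^{-2}\Phi_B(\widetilde\rho_v)\lesssim R^3u_v(x,s(x)/2)+R^{-197}M_v(x)+1,
\]
where $M_v$ is the Hardy--Littlewood maximal function of $|\chi|^2\widetilde\rho_v$. By Kolmogorov's inequality,
\[
\fint_Z\log(1+R^{-197}M_v)\lesssim(R^{-197}/|Z|)^{1/2}\le1.
\]
Comparing heat kernels gives $u_v(x+\sqrt s\,\omega,s)\gtrsim e^{-|\omega|^2/2}u_v(x,s/2)$, hence $\ell_v(s/2)\le e^{s\Delta}\ell_v(s)+C$. Taking logarithms and averaging, we conclude that
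\begin{equation}\label{eq:lower}
\mathcal I\ge(\tfrac23-\tfrac3{10})\log\Theta-C.
\end{equation}

For the upper bound, let $h(s)=e^{s\Delta}1_{Z_s}$, where $Z_s=\{x\in Z\colon s(x)\le s\}$. Then $0\le h\le1$, and $h$ solves the heat equation except at finitely many jumps. Between jumps, $\int h^2$ decreases at the rate $2\int|\nabla h|^2$. The jumps increase it by at most $2|Z|$ in total. Thus $\int_0^\delta\int|\nabla h|^2\le|Z|$.

The jumps of $\int h\ell$ add up to $|Z|\,\mathcal I$. Between jumps, its derivative is at least $-2\int\nabla h\cdot\nabla\ell$. By Lemma~\ref{lem:mixing},
\[
\mathcal I\le\frac1{|Z|}\int h(\delta)\ell(\delta)+C|Z|^{-1/2}\delta^{\sigma/24}.
\]
By \eqref{eq:Z}, the last term is bounded. By \eqref{eq:Z}, Jensen's inequality, and $\|u_v(\delta)\|_1\lesssim1$, the first term is at most $\log(1+C\Theta^{0.2})$. This contradicts \eqref{eq:lower} for small $\delta$.

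\textbf{Part~V: conclusion.}
Return to the original coordinates. We have found a ball $B_1$, of some radius $r_1$, with $m(B_1)\ge\delta$ and $|X\cap Q|\ge\delta r_1^3$. For every $v$,
\[
\delta|X\cap Q|\le|X\cap Q\cap B_1|\le\int_{B_1}\rho_v'\le4r_1\varphi_v(Q).
\]
Hence $\varphi_v(Q)\gtrsim\delta^{4/3}|X\cap Q|^{2/3}$, and $A_*\lesssim\delta^{-2}$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and the corollaries}\label{sec:main}

In this section $S$ is regular unless stated otherwise, the subsets $A,A_i$ of $S$ are bounded, and
\[
\E g(x)=\int_Se^{2\pi ix\cdot z}g(z)\,d\mu(z).
\]
We first prove a level set estimate when the conormals lie in a given ellipsoid, with a small loss in its volume.

\begin{lemma}\label{lem:local}
Let $\varepsilon>0$, $\Lambda\ge2$, and $\lambda\ge1/\Lambda$. Let $|g|\le1_A$, where $\mu(A)\le1$ and $\n(A)$ lies in an ellipsoid of volume at most $\Lambda$. Then
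\[
|\{|\E g|>\lambda\}|\le C_\varepsilon\Lambda^\varepsilon\mu(A)\lambda^{-7/2}.
\]
\end{lemma}

\begin{proof}
After a unimodular map, the ellipsoid is a ball. By Lemma~\ref{lem:conormal}(1), the part of $A$ where $|\n|\le c\lambda$ contributes at most $\lambda/2$ to $\E g$. We split the rest into $O(\log\Lambda)$ pieces according to the index, sign, and dyadic size of the largest coordinate of $\n$. On each piece, another unimodular map arranges $-2\le\n_3\le-1$.

Therefore, after replacing $\lambda$ by $c\lambda/\log\Lambda$ and $\Lambda$ by a fixed power of it, we may assume that $A$ lies on a graph. We identify $A$ with its projection, on which
\[
\det D^2\phi\approx1,\qquad|\nabla\phi|\le\Lambda.
\]
The measure $\nu(U)=\mu(A\cap\{\nabla\phi\in U\})$ on $\R^2$ then satisfies $\nu(U)\le\min(1,C|U|)$.

Let $0<\sigma\le1/4$ be small. Let $\kappa$ be given by Theorem~\ref{thm:broad} for $\sigma$ and $C_0=C/\sigma$, with $C$ a large absolute constant. We may decrease $\kappa$, and we may assume that $\Lambda$ is large in terms of $\kappa$.

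\textbf{Part~I: choice of an ellipse.}
For a function $\psi$ on $\R^2$ put $F[\psi]=\E(g\cdot\psi\circ\nabla\phi)$. Let $E$ be the image of the unit disc under an affine map $T$. We call $\psi$ \emph{adapted to $E$} if $\|\nabla^j(\psi\circ T)\|_\infty\le\kappa^{-j}$ for $j=0,1,2$.

Fix $x$ with $|\E g(x)|>\lambda$. Let $a(E)$ be the supremum of $|F[\psi](x)|$ over the $\psi$ adapted to $E$ and supported in $E$. Then $a(E)\le\nu(E)$. Testing on a disc of radius $C\Lambda$ shows that
\[
\lambda\Lambda^{-2\sigma}\lesssim\sup_Ea(E)|E|^{-\sigma}<\infty.
\]
By Lemma~\ref{lem:net}(1), the supremum is attained up to an absolute constant by some $E\in\mathcal N$. Since $a(E)\lesssim|E|$, this ellipse satisfies
\[
|E|\gtrsim\Lambda^{-2},\qquad a(E)\gtrsim\lambda_1\coloneqq\lambda\Lambda^{-4\sigma}.
\]

For $v\in\kappa\Z^2$ with $|v|\le2$, let $D_v=T(B(v,\kappa))\subseteq3E$. Let $a_v$ be the supremum of $|F[\psi](x)|$ over the $\psi$ adapted to $E$ and supported in $D_v$. A partition of unity gives $a(E)\lesssim\sum_va_v$.

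If $\Sigma$ is a strip of width $\tau\in[\kappa,1]$, the sets $D_v$ with $v\in\Sigma$ lie in an ellipse $E_\Sigma\subseteq CE$ of area $\approx\tau|E|$. We add nearly extremal functions for these $a_v$, with suitable phases. The sum is a bounded multiple of a function adapted to $E_\Sigma$. By the choice of $E$,
\[
\sum_{v\in\Sigma}a_v\lesssim a(E_\Sigma)\lesssim\tau^\sigma a(E)\lesssim\tau^\sigma\sum_va_v,
\]
with absolute constants.

Discard the $v$ with $a_v\le c\kappa^2\sum_{v'}a_{v'}$, which carry at most half of the sum. The others satisfy $\Lambda^{-3}\le a_v\le\nu(D_v)\le1$. We pigeonhole $\nu(D_v)$ among $O(1/\sigma)$ fixed intervals $[w,\Lambda^\sigma w]$ and normalize the weights $a_v$. This gives a set $V$ supporting a probability measure that satisfies \eqref{eq:frostman}, with
\begin{equation}\label{eq:V}
a_v\gtrsim\kappa^2\lambda_1,\qquad w\le\nu(D_v)\le\Lambda^\sigma w,\qquad v\in V.
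\end{equation}

From now on constants may depend on $\sigma$. Expanding $\psi\circ T$ in a Fourier series on a square of side $4\kappa$, we find
\[
a_v^2\lesssim\rho_{E,v}(x)\coloneqq\sum_{k\in\Z^2}(1+|k|)^{-4}\big|F\big[1_{D_v}e^{2\pi ik\cdot T^{-1}(\cdot)/(4\kappa)}\big](x)\big|^2.
\]
There are $O(1)$ possibilities for $(V,w)$, and we fix one. Let $\mathcal N'$ be the set of the ellipses chosen together with $(V,w)$ for some $x$. It suffices to estimate $\sum_{E\in\mathcal N'}|X_E|$, where
\[
X_E=\Big\{\min_{v\in V}\rho_{E,v}\ge c\lambda_1^2\Big\}.
\]

By \eqref{eq:frostman}, the set $V$ lies in no strip of width $(2C_0)^{-1/\sigma}$, and $\kappa$ is much smaller than this width. Fix $v_1\in V$. For every norm on $\R^2$ there is then $v\in V$ such that, in that norm,
\begin{equation}\label{eq:spread}
\operatorname{dist}(D_{v_1},D_v)\gtrsim\diam E.
\end{equation}
Both sets meet $B(0,\Lambda)$, so the Euclidean diameter of $E$ is $O(\Lambda)$. Hence both axes of $E$ lie between $c\Lambda^{-3}$ and $C\Lambda$.

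\textbf{Part~II: the broad estimate.}
Write $Tu=Lu+u_0$. In the variables $(L^{-1}(y+tu_0),t)$, the function $\rho_{E,v}$ is a continuous $(v,\kappa)$-beam of flux $O(\nu(D_v)/|E|)$. To obtain a globally defined phase, we replace $\phi$ by the supremum of its tangent planes with slope in $D_v$. Theorem~\ref{thm:broad}, \eqref{eq:V}, and $w\lesssim|E|$ give
\[
|X_E|\lesssim|E|\Big(\frac{\Lambda^\sigma w}{|E|\lambda_1^2}\Big)^{3/2}\lesssim\Lambda^{2\sigma}w\lambda_1^{-3}.
\]
By \eqref{eq:spread}, the pairs of points of $3E$ at distance $\gtrsim\diam E$ have $\nu\times\nu$-measure at least $w^2$. By Lemma~\ref{lem:net}(2), each pair occurs for $O(\log\Lambda)$ ellipses. Thus $\#\mathcal N'\lesssim\mu(A)^2w^{-2}\log\Lambda$, and
\begin{equation}\label{eq:broadsum}
\sum_{E\in\mathcal N'}|X_E|\lesssim\Lambda^{3\sigma}\mu(A)^2w^{-1}\lambda_1^{-3}.
\end{equation}

\textbf{Part~III: the bilinear estimate.}
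For $\xi\in A$, let $\diam_\xi E$ be the diameter of $E$ in the norm $Q_\xi^{1/2}$. By \eqref{eq:spread}, we can partition $A\cap\{\nabla\phi\in D_{v_1}\}$ into measurable sets $A_v$, $v\in V$, such that
\[
Q_\xi(\nabla\phi(\xi)-u)\gtrsim(\diam_\xi E)^2,\qquad\xi\in A_v,\ u\in D_v.
\]
Define $\rho^{v}$ like $\rho_{E,v_1}$, with $g1_{A_v}$ in place of $g$. Then $\rho_{E,v_1}\lesssim\sum_v\rho^v$, so $\sum_v\rho^v\rho_{E,v}\gtrsim\lambda_1^4$ on $X_E$. Applying Lemma~\ref{lem:bilinear} to each term of the series, we obtain
\[
\lambda_1^4|X_E|\lesssim\Lambda^\sigma w\int_{A\cap\{\nabla\phi\in3E\}}\frac{|E|}{(\diam_\xi E)^2}\,d\xi.
\]
Fix $\xi\in A$. The unit disc of $Q_\xi$ has area $\approx1$. As $E$ ranges over $\mathcal N'$, the pair $(|E|,\diam_\xi E)$ takes $O(\log^2\Lambda)$ dyadic values. By Lemma~\ref{lem:net}(2), each value contributes $O(1)$ to the sum of the integrands. Thus
\begin{equation}\label{eq:narrowsum}
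\sum_{E\in\mathcal N'}|X_E|\lesssim\Lambda^{2\sigma}\mu(A)\,w\,\lambda_1^{-4}.
\end{equation}
The geometric mean of \eqref{eq:broadsum} and \eqref{eq:narrowsum} is $O(\Lambda^{17\sigma}\mu(A)^{3/2}\lambda^{-7/2})$. Taking $\sigma$ small proves the lemma.
\end{proof}

Next, we show that large values of $\E g$ force the conormals to concentrate in an ellipsoid. The change of variables in the proof goes back to Oberlin \cite{O1}. Here we arrange that it is at most two-to-one.

\begin{lemma}\label{lem:inverse}
There is an absolute constant $C$ with the following property. Let $0<\eta\le1/2$, and let $|g_i|\le1_{A_i}$ with $\mu(A_i)\le1$ for $i=1,2$. Assume that
\[
|\{|\E g_1|>\eta,\ |\E g_2|>\eta\}|>\eta.
\]
\begin{enumerate}
\item There is an ellipsoid $L$ with $|L|\le\eta^{-C}$ and $\mu(A_1\cap\{\n\in L\})\ge\eta^C$.
\item If $\n(A_i)\subseteq L_i$ for ellipsoids $L_i$ with $|L_i|\le1/\eta$, then $L_1\subseteq\eta^{-C}L_2$.
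\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $S$ is the graph of $\phi$ over $\R^2$. Put $g_3=g_2$ and $A_3=A_2$.

\textbf{Part~I: many triples have small determinant.}
Cut $S$ along level sets of $\partial_1\phi$ into $O(1/\eta)$ slabs, each meeting $A_1\cup A_2$ in measure at most $\eta/10$. If $|\E g_i(x)|>\eta$, then at least three slabs contribute at least $c\eta^2$ to $\E g_i(x)$ in absolute value.

By pigeonholing, there are parts $A_i'\subseteq A_i$ in three distinct slabs and a set $X$ with $\eta^C\le|X|<\infty$ on which $P=\prod_i\E(g_i1_{A_i'})$ satisfies $|P|\ge\eta^C$. Let $h=1_XP/|P|$. Then
\[
\eta^C|X|\le\int_{A_1'\times A_2'\times A_3'}|\widehat h(z_1+z_2+z_3)|\,d\mu^3,\qquad\|\widehat h\|_\infty\le|X|=\|\widehat h\|_2^2.
\]
Hence a superlevel set $U$ of $|\widehat h|$ has $|U|\le\eta^{-C}$ and contains $z_1+z_2+z_3$ for a set of triples of measure at least $\eta^C$.

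Rename the three variables $z_-,z_0,z_+$ in increasing order of $\partial_1\phi$. Apply Cauchy--Schwarz in $z_0$ and fix two of the resulting five variables. This gives translates $U_\pm$ of $U$ and a set $\mathcal T$ of triples, of measure at least $\eta^C$, on which
\[
\Gamma(z_-,z_0,z_+)\coloneqq(z_0+z_-,z_0+z_+)\in U_-\times U_+.
\]

The map $\Gamma$ is at most two-to-one on the product of the slabs. Indeed, fix its values $(\zeta_\pm,\tau_\pm)$ and define the strictly convex functions
\[
\Psi_\pm(\xi)=\phi(\xi)+\phi(\zeta_\pm-\xi)-\tau_\pm.
\]
If $z_0=(\xi,\phi(\xi))$ comes from a preimage, then $\Psi_\pm(\xi)=0$ and $\partial_1\Psi_+(\xi)<0<\partial_1\Psi_-(\xi)$. So a convex combination $\Psi$ of $\Psi_\pm$ has $\partial_1\Psi(\xi)=0$. For every other point $\xi'$ of $\{\Psi_+\le0,\Psi_-\le0\}$ we get
\[
0\ge\Psi(\xi')>\partial_2\Psi(\xi)(\xi'_2-\xi_2).
\]
Thus $\xi$ is the unique maximizer or the unique minimizer of the second coordinate on that set.

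A direct computation shows that the Jacobian of $\Gamma$ with respect to $\mu^3$ is $\Delta=|\det(\n(z_1),\n(z_2),\n(z_3))|$. By the area formula, $\int_{\mathcal T}\Delta\,d\mu^3\le2|U|^2$. Therefore $\Delta\le\eta^{-C}$ on a set $\mathcal T'\subseteq A_1\times A_2\times A_3$ of measure at least $\eta^C$.

\textbf{Part~II: the ellipsoid.}
For a set of pairs $(z_1,z_2)$ of measure at least $\eta^C$, the fibre of $\mathcal T'$ has measure at least $\eta^C$. We apply Lemma~\ref{lem:conormal}(2) to these fibres and use Fubini's theorem. This gives three points of $A_3$, with conormals $b_1,b_2,b_3$ and $|\det(b_j)|\ge\eta^C$, that all lie in the fibre for a set of pairs of measure at least $\eta^C$.

Repeating the argument in the variable $z_2$, we find $a_1,a_2,a_3\in\n(A_2)$ with $|\det(a_i)|\ge\eta^C$ such that
\[
\mu(A_1\cap\{\n\in L_0\})\ge\eta^C,\qquad L_0=\{y\colon|y\cdot(a_i\times b_j)|\le\eta^{-C}\text{ for all }i,j\}.
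\]

The convex hull $W$ of the vectors $\pm a_i\times b_j$ has volume $\gtrsim|\det(a_i)\det(b_j)|$. Indeed, $3W$ contains $a\times b$ for all $a$ and $b$ in the images of the unit ball under the matrices $(a_i)$ and $(b_j)$. By linear invariance, we may assume that the first image is the unit ball and that the second has semi-axes $l_1\ge l_2\ge l_3$. Then $3W$ contains orthogonal vectors of lengths $l_1,l_1,l_2$.

Consequently $|L_0|\le\eta^{-C}$, and (1) follows from John's theorem.

For (2), apply a unimodular map so that $L_2$ is a ball. Its radius lies between $\eta^C$ and $1/\eta$. Then $W$ lies in $B(0,\eta^{-2})$ and has volume at least $\eta^C$, so it contains $B(0,\eta^C)$. Hence $L_0\subseteq B(0,\eta^{-C})$. By Lemma~\ref{lem:conormal}(1), we have $|L_1\cap L_0|\ge\eta^C$, so $L_1$ contains $B(0,\eta^C)$. Since $|L_1|\le1/\eta$, we conclude that $L_1\subseteq\eta^{-C}L_2$.
\end{proof}

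\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $p=1$ is trivial.

\textbf{Part~I: reductions.}
Split a convex surface into six parts according to the index and sign of the largest coordinate of the outer normal. Each part lies on the graph of a Lipschitz convex function $\phi$ on $\R^2$, the supremum of the corresponding supporting planes. The curvatures of the surface and of the graph agree almost everywhere on that part.

Mollifying $\phi$ and adding $|\xi|^2/k$, we get smooth functions $\phi_k$ with positive definite Hessians such that $\phi_k\to\phi$ pointwise and $D^2\phi_k\to D^2\phi$ almost everywhere. By Fatou's lemma, it suffices to treat regular surfaces.

We claim that, if $|g|\le1_A$ and $\mu(A)=1$, then
\begin{equation}\label{eq:level}
|\{|\E g|>\lambda\}|\le C_s\lambda^{-s},\qquad\lambda>0,\ s>7/2.
\end{equation}
By dilating the surface, \eqref{eq:level} gives $|\{|\E g|>\lambda\}|\le C_s\mu(A)^{s-2}\lambda^{-s}$ for every $A$. Thus $\E$ is of restricted weak type $(r,s)$ whenever $s>7/2$ and $1/r=1-2/s$. Since $r<s$, the Marcinkiewicz theorem gives the strong type in the same range. By duality this is the theorem, with $s=p'$ and $r=q'$.

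\textbf{Part~II: decomposition of $A$.}
To prove \eqref{eq:level} we may assume $\lambda\le1/2$. We remove pieces from $A$ one at a time. As long as the remainder $A_0$ satisfies $|\{|\E(g1_{A_0})|>\lambda/4\}|>1$, Lemma~\ref{lem:inverse}(1) provides a piece $A_j\subseteq A_0$ and an ellipsoid $L_j$ with
\[
\mu(A_j)\ge\lambda^C,\qquad\n(A_j)\subseteq L_j,\qquad|L_j|\le\lambda^{-C}.
\]
The process stops after $J\le\lambda^{-C}$ steps. Put $F_j=\E(g1_{A_j})$. Let $\eta$ be a fixed power of $\lambda$ such that $J^2\eta\le\lambda/4$ and $|L_j|\le1/\eta$ for all $j$.

We define a graph on $\{1,\dots,J\}$ by joining $j$ and $k$ if $|\{|F_j|>\eta,|F_k|>\eta\}|>\eta$. By Lemma~\ref{lem:inverse}(2), adjacent vertices satisfy $L_j\subseteq\lambda^{-C}L_k$. For all $x$ outside a set of measure at most $2$, we have $|\E(g1_{A_0})(x)|\le\lambda/4$ and the set $\{j\colon|F_j(x)|>\eta\}$ is a clique.

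\textbf{Part~III: grouping the pieces.}
Fix $0<\varepsilon<1$ and give the vertex $j$ the mass $\mu(A_j)$. We use the standard ball growing argument, as in \cite{AP}. Choose a vertex, and let $\mathcal B_k$ be the ball of radius $k$ around it in the graph. For some $k\le C/\varepsilon$, the mass of $\mathcal B_{k+1}$ is at most $\lambda^{-\varepsilon}$ times that of $\mathcal B_k$. We call $\mathcal B_{k+1}$ a cluster, delete $\mathcal B_k$, and repeat in the remaining graph.

Every clique lies in a cluster, namely the one formed when its first vertex is deleted. For a cluster $\mathcal K$ let $A_{\mathcal K}=\bigcup_{j\in\mathcal K}A_j$. Then $\sum_{\mathcal K}\mu(A_{\mathcal K})\le\lambda^{-\varepsilon}$, and $\n(A_{\mathcal K})$ lies in an ellipsoid of volume at most $\Lambda=\lambda^{-C/\varepsilon}$.

If $|\E g(x)|>\lambda$ and $x$ is not in the exceptional set, then $|\E(g1_{A_{\mathcal K}})(x)|>\lambda/2$ for some cluster $\mathcal K$. By Lemma~\ref{lem:local} with exponent $\varepsilon^2$,
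\[
|\{|\E g|>\lambda\}|\le2+C_\varepsilon\Lambda^{\varepsilon^2}\lambda^{-7/2}\sum_{\mathcal K}\mu(A_{\mathcal K})\le C_\varepsilon\lambda^{-7/2-C\varepsilon}.
\]
This proves \eqref{eq:level}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:max}]
Kova\v c \cite[Theorem~1]{K} proved the following. Suppose that \eqref{eq:restriction} holds with $1\le p\le2$ and $p<q<\infty$. Let $\psi$ be a finite measure such that $\widehat\psi$ is smooth and $|\nabla\widehat\psi(x)|\lesssim(1+|x|)^{-1-c}$ for some $c>0$. Then \eqref{eq:restriction} holds with $\widehat f$ replaced by $\sup_r|\widehat f*\psi_r|$, where $\psi_r$ are the mass preserving dilates of $\psi$. The new constant depends only on $p$, $q$, $\psi$, and the original constant.

In our range $q>7/4>p$, and the normalized indicator of the unit ball of $\R^3$ satisfies the hypothesis with $c=1$. Theorem~\ref{thm:main} thus gives the estimate for Schwartz functions. It extends to $L^p$ by density, the Hausdorff--Young inequality, and Fatou's lemma.
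\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ae}]
The function $\limsup_{r\to0}|\fint_{B(\cdot,r)}\widehat f-\mathcal Rf|$ does not change if we subtract a Schwartz function $h$ from $f$. By Theorem~\ref{thm:main} and Corollary~\ref{cor:max}, its $L^q(S,\mu)$ norm is $O(\|f-h\|_p)$. Hence it vanishes $\mu$-almost everywhere.
\end{proof}

\end{document}
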